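\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{nthm}{Theorem}[section]
\newtheorem{nprop}[nthm]{Proposition}
\newtheorem{nlemma}[nthm]{Lemma}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\mot}{\mathfrak h}
\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sD}{\mathsf D}
\newcommand{\sh}{\mathsf h}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\ad}{\mathrm{ad}}

\title{Multiplicative decomposition of the motive of the elliptic Hitchin fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

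\begin{abstract}
Consider the $\mathrm{GL}_N$ Hitchin fibration over the locus of integral spectral curves. Its fibres are compactified Jacobians of locally planar curves. In every rank and degree, we construct a decomposition of its relative Chow motive which lifts the decomposition theorem, respects the intersection product, and satisfies hard Lefschetz.

This extends the theorems of Deninger--Murre and K\"unnemann across all singular fibres in this locus. It proves there a conjecture of Bae, Maulik, Shen and Yin on multiplicative motivic decompositions, whose cohomological version was recently established by Maulik, Shen and Yin.
\end{abstract}

\section{Introduction}
Let $\Sigma$ be a smooth projective complex curve of genus $g_\Sigma\ge2$, and fix integers $N\ge2$ and $d$. Let $B$ be the space of integral spectral curves of degree $N$ in $T^*\Sigma$, known as the elliptic locus. Let $\pi:M\to B$ be the Hitchin fibration for Higgs bundles of rank $N$ and degree $d$. The variety $M$ is smooth. The fibre over a curve $C$ is its compactified Jacobian, which is integral of dimension $g=N^2(g_\Sigma-1)+1$.

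The Chow ring of an abelian scheme is graded by the eigenspaces of multiplication by an integer. There is no such map on a singular compactified Jacobian. Nevertheless we have the following statement, in which, as everywhere below, coefficients are rational.

\begin{nprop}\label{prop:ring}
For every $B$-scheme $T$ of finite type, the motivic cohomology ring of $M\times_BT$ carries an additional grading in degrees $0,\dots,2g$. The grading is natural in $T$ and compatible with products, and it lifts a splitting of the perverse filtration of $\pi$.
\end{nprop}

\subsection{Motivic decomposition}
This is a consequence of an identity between cycles on $M^3_B=M\times_BM\times_BM$. Let $\mot(M)$ be the Chow motive of $M$ over $B$, in the sense of Corti and Hanamura \cite{CH}. Its endomorphisms are classes on $M\times_BM$, and its product is the small diagonal $\mu_M\in\CH_*(M^3_B)$.

\begin{nthm}\label{thm:main}
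There is a decomposition $\mot(M)=\bigoplus_{k=0}^{2g}\mot_k$, with projectors $\pi_k$, having the following properties.
\begin{enumerate}[(i)]
\item The realisation of $\mot_k$ is ${}^p\mathcal H^{k+\dim B}(R\pi_*\QQ)[-k-\dim B]$.
\item If $k\ne i+j$, then $\pi_k\circ\mu_M\circ(\pi_i\times\pi_j)=0$ in $\CH_*(M^3_B)$.
\item There is a relatively ample class $\Theta\in\CH^1(\mot_2)$ such that $\Theta^{k}:\mot_{g-k}\to\mot_{g+k}(k)$ is an isomorphism for $0\le k\le g$.
\end{enumerate}
\end{nthm}

We do not prove that the decomposition is stable under the Fourier transform, and we make no claim outside the elliptic locus.

\subsection{On the proof}
Hecke correspondences complete $\Theta$ to an $\mathfrak{sl}_2$-triple $(\Theta,h,f)$. The eigenspaces of $h$ define a decreasing \emph{Lefschetz filtration}. We prove that it is multiplicative, and that it is opposite to the increasing multiplicative filtration of \cite{MSY1}.

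Multiplicativity is the difficult step. It amounts to a lower bound on the weights of $\mu_M$. Such a bound cannot be checked over the smooth curves, because the part of $M^3_B$ over the discriminant is much larger than the diagonal.

We therefore study the cycles obtained from $\mu_M$ by Hecke operators in the three factors. We model them by an explicit module of rational functions, and show that all relations in this module come from finite Weyl groups. Relations of that kind hold in Chow groups. In the model, $\mu_M$ becomes the inverse of the Vandermonde determinant, and the integrand of $h$ becomes an Euler vector field, whose eigenvalues are bounded by partial fractions. A recursion over configuration spaces of $\Sigma$ transfers the bound to $h$.

\subsection{Relation to existing work}
For abelian schemes the theorem is due to Deninger--Murre \cite{DM} and K\"unnemann \cite{Kun}, following Beauville. For an integral locally planar curve, Rennemo \cite{Ren} used a Weyl algebra acting on Hilbert schemes to grade the homology and Chow groups of the compactified Jacobian. In cohomology his grading splits the perverse filtration of \cite{MY,MS}, and he asked whether it respects the cup product. Maulik, Shen and Yin proved that the filtration is multiplicative, also motivically \cite{MSY1}.

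Bae, Maulik, Shen and Yin \cite{BMSY} showed that multiplicative splittings can fail to exist for families of nodal curves. They conjectured that for Lagrangian families there is a motivic one, which should also be Fourier stable \cite[Conj.\ 3.1]{BMSY}. For the Hitchin system, multiplicativity and Lefschetz symmetry of the motivic decomposition are posed as open problems in \cite[\S0.1]{MSY2}. Theorem \ref{thm:main} solves both over the elliptic locus.

The closest earlier result is \cite[Thm.\ 0.7]{MSY3}, which gives a multiplicative decomposition of $R\pi_*\QQ$ for every Lagrangian compactified Jacobian fibration. Its proof uses deformation quantisation and an index theorem, and yields identities in Borel--Moore homology. We do not use it. Our grading is not asserted to agree with those of \cite{MSY3} or \cite{Ren}.

The operators of Section \ref{sec:operators} are modelled on those of Polishchuk \cite{Pol} and Hausel--Mellit--Minets--Schiffmann \cite{HMMS}. As in \cite{Ren}, we find their commutators by dimension counts in a smooth family. The action in Section \ref{sec:hecke} is a version of Yun's global Springer theory \cite{Yun}. Section \ref{sec:steinberg} adapts to Chow groups arguments used for preprojective stacks \cite{Dav,SV}. The cohomological form of the oppositeness statement was conjectured in \cite{MY} and proved in \cite{Yuan,MSY3}. Our proof of it uses the idea of higher discriminants \cite{MS2}.

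\subsection{Outline of the paper}
Section \ref{sec:operators} constructs the Lefschetz filtration, and Section \ref{sec:main} reduces the theorem to two of its properties. Section \ref{sec:hecke} introduces the model by rational functions, and Section \ref{sec:mult} uses it to prove multiplicativity. The two results which justify the model are proved in Sections \ref{sec:steinberg} and \ref{sec:presentation}. Section \ref{sec:opposite} compares the two filtrations.

\section{Definition of the operators}\label{sec:operators}

\subsection{Families of covers}
For use in Section \ref{sec:opposite}, we work here in greater generality. Let $B$ be a smooth connected variety carrying a flat family of integral locally planar curves of genus $g$, with finite maps of degree $N$ to $\Sigma$. We identify a rank one torsion free sheaf with its pushforward $E$ to $\Sigma$. Let $M_d$ be the relative compactified Jacobian with $\deg E=d$, and assume that it is smooth. Then the locus of curves with $\delta$-invariant at least $i$ has codimension at least $i$ \cite{DH,FGS}.

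Consider tuples $(E'\subset E,x_1,\dots,x_n)$, where $x_i\in\Sigma$ and $E'$ is a subsheaf on the cover, of fixed colength, which agrees with $E$ away from the $x_i$. Call a tuple \emph{general} if the curve is smooth and the $x_i$ are distinct and are not branch points.

\begin{nlemma}\label{lem:dim}
The general tuples form a space of dimension $\dim M+n$, and the others form a space of smaller dimension. The same holds for chains of subsheaves between $E$ and $E(-x_i)$ at distinct points $x_i$.
\end{nlemma}
\begin{proof}
For fixed $E$ and $x_i$, the remaining data lie in a product of affine Springer fibres. Its dimension is the sum $\delta'$ of the $\delta$-invariants over the $x_i$ \cite{KL,Bez}. A given value $\delta'>0$ occurs in codimension at least $\delta'+1$ in $B\times\Sigma^n$.
\end{proof}

\subsection{Hecke operators}
For $1\le k\le N$, take the closure of the general locus in the space of $E(-x)\subset E'\subset E$ with $E/E'$ of length $k$. It defines a correspondence $T_k$ from $M_{d-k}\times\Sigma$ to $M_d\times\Sigma$ over $B\times\Sigma$.

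By Lemma \ref{lem:dim}, composites of the $T_k$ are determined on the general locus. Thus they commute, at equal or at independent points of $\Sigma$. Let $W$ be the symmetric group. Sending the elementary symmetric function $e_k$ to $T_k$ defines an action of $\QQ[Y_1^{\pm1},\dots,Y_N^{\pm1}]^W$. On the general locus, $Y_i$ twists down by the $i$-th point over $x$. Transposition inverts the $Y_i$.

Write $\int$ for pushforward along $\Sigma$, and put
\[
\theta=-\frac1{2N}\int\mathrm{ch}_2(\mathcal End\,E)\in\CH^1(M_d),\qquad
\langle Y^\lambda,Y^{\lambda'}\rangle=(\bar\lambda\cdot\bar\lambda')\,Y^{\lambda+\lambda'},
\]
where $\bar\lambda$ is the projection of $\lambda$ to the hyperplane $\sum\lambda_i=0$.

\begin{nlemma}\label{lem:comm}
For symmetric $r,r'$ we have $[[r(x),\theta],r'(x')]=\Delta_*\langle r,r'\rangle$ over $B\times\Sigma^2$, where $\Delta$ is the diagonal of $\Sigma$.
\end{nlemma}
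\begin{proof}
Both sides are derivations in $r$ and $r'$, so take $r=e_k$ and $r'=e_l$. The two sides are classes of dimension $\dim M+1$ on the space of tuples $(E''\subset E,x,x')$. We may discard the locus where $x=x'$ lies under a singular point, since it has dimension at most $\dim M$.

Let $Z$ be the closure of the general locus in the space of squares $E''\subset E_1,E_2\subset E$, where $E_1$ is modified at $x$ and $E_2$ at $x'$. The left side is the pushforward from $Z$ of $\theta(E_1)+\theta(E_2)-\theta(E)-\theta(E'')$. By Riemann--Roch this is the divisor
\[
\operatorname{div}\det(E_2/E''\to E/E_1)-\tfrac{kl}N[x=x'].
\]
It is supported on $x=x'$, so its pushforward is determined on the general locus for $n=1$. On the sheet indexed by $Y^\lambda,Y^{\lambda'}$, the determinant vanishes to order $\lambda\cdot\lambda'$.
\end{proof}

Let $R$ be the ring of symmetric Laurent polynomials of degree $0$, and let $\mathfrak m$ be its maximal ideal at $(1,\dots,1)$.

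\begin{nlemma}\label{lem:nilp}
A power of $\mathfrak m$ acts as zero.
\end{nlemma}
\begin{proof}
The correspondence $T=\int T_1$ raises dimension by one, so $T^{g+1}=0$. Let $p_k$ be the power sum and $a=[p_k,\theta]$. By Lemma \ref{lem:comm},
\[
b:=[a,T]=k(p_{k+1}-p_kp_1/N),
\]
and $b$ commutes with $T$. Hence $n!\,b^n=\pm(\ad\,T)^n(a^n)=0$ for $n>2g$. The common zero locus of these elements $b$ is $Y_1=\dots=Y_N$.
\end{proof}

\subsection{The Lefschetz filtration}
For $\sum\lambda_i=0$ write $Y^\lambda=\exp\sum\lambda_i\xi_i$, where $\sum\xi_i=0$. The element $\mathsf f=\frac12\sum\xi_i^2$ of the completion $\widehat R$ acts by Lemma \ref{lem:nilp}. Put
\[
f_0=\int\mathsf f,\qquad \sh=[\mathsf f,\theta],\qquad h_0=[\theta,f_0]=-\int\sh.
\]
The transpose of $h_0$ is $-h_0$. As $\langle\mathsf f,\mathsf f\rangle=2\mathsf f$, Lemma \ref{lem:comm} gives $[h_0,f_0]=-2f_0$, and so
\[
[\theta,f_0^{k+1}]=(k+1)(h_0+k)f_0^k.
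\]
Thus in any module, $h_0+k$ maps $\ker f_0\cap\operatorname{im}f_0^k$ into $\ker f_0\cap\operatorname{im}f_0^{k+1}$. Since $f_0^{g+1}=0$, filtering by the $\ker f_0^j$ shows that $h_0$ satisfies a polynomial equation with integer roots.

Let $M'$ be a fibre of $\det:M\to\mathrm{Pic}^d\Sigma$, and let $J_\Sigma$ be the Jacobian. The Galois cover $M'\times J_\Sigma\to M$ gives an isomorphism of algebras
\[
\mot(M)=\mot(M')^{J_\Sigma[N]}\otimes\mot(J_\Sigma).
\]
The correspondences in $R$ preserve determinants. They and $\theta$ are invariant under $J_\Sigma$, so they act through the first factor. On the second factor, take K\"unnemann's $\mathfrak{sl}_2$-triple for a symmetric ample class \cite{Kun}, whose eigenspaces are the multiplicative decomposition of \cite{DM}. Adding it to $(\theta,h_0,f_0)$ gives $(\Theta,h,f)$. The class $\Theta$ is relatively ample, since $\theta$ restricts to the theta class on $M'$.

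Let $L_k\subset\mot(M)$ be the generalised eigenspace of $h$ for the eigenvalue $k-g$. The Lefschetz filtration is $L_{\ge k}=\bigoplus_{i\ge k}L_i$.

\section{Proof of main theorem from properties of the filtration}\label{sec:main}
We use the following theorem of Maulik, Shen and Yin \cite[Cor.\ 4.5]{MSY1}; see also \cite[\S2]{MSY2}. Take a family of integral locally planar curves with a multisection, over a smooth base, with smooth relative compactified Jacobian $M$. Then $\mot(M)$ has a chain of direct summands
\[
P_0\subset P_1\subset\dots\subset P_{2g}=\mot(M)
\]
which realise the perverse truncations ${}^p\tau_{\le k+\dim B}R\pi_*\QQ$ and satisfy $P_i\cdot P_j\subset P_{i+j}$. The projectors are formed from Riemann--Roch classes of Arinkin's Poincar\'e sheaf, so they commute with pullback of such families. As multisection we take the fibre over a fixed point of $\Sigma$.

From now on $M\to B$ is again the Hitchin fibration.

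\begin{nprop}\label{prop:mult}
The operators $(\Theta,h,f)$ form an $\mathfrak{sl}_2$-triple, and $L_{\ge i}\cdot L_{\ge j}\subset L_{\ge i+j}$.
\end{nprop}

\begin{nprop}\label{prop:opp}
The projection $P_k\to L_{\le k}$ is an isomorphism for every $k$.
\end{nprop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mot_k\subset P_k$ be the preimage of $L_k$. Then $P_k=\bigoplus_{i\le k}\mot_i$ and $L_{\ge k}=\bigoplus_{i\ge k}\mot_i$. This gives (i), and also (ii), since both filtrations are multiplicative.

We have $1\in\CH^0(L_0)$, and hence $\Theta\in\CH^1(L_2)$. On the geometric generic fibre, $\mot_k$ is isomorphic to the $k$-th Deninger--Murre summand \cite{Kim}, which carries no divisor classes for $k>2$. A divisor class vanishing on this fibre is zero, because the fibres of $\pi$ are integral and $B$ is open in an affine space. So $\Theta\in\CH^1(\mot_2)$. The isomorphisms $\mot_k\to L_k$ therefore commute with $\Theta$, and (iii) follows from the representation theory of $\mathfrak{sl}_2$.
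\end{proof}

Chow motives over $B$ embed in mixed motives over $B$ \cite{Jin}, so Proposition \ref{prop:ring} follows by proper base change.

\section{Hecke algebra formalism}\label{sec:hecke}

\subsection{The algebra}
Let $S$ be the polynomial ring in $N$ variables generated by $\hbar$ and $\ell_i$, $i\in\ZZ$, subject to $\ell_{i+N}=\ell_i+\hbar$ and $\ell_1+\dots+\ell_N=0$. Let $F$ be its fraction field. The \emph{roots} are the $\ell_i-\ell_j$ with $i\not\equiv j\bmod N$. The simple roots are $\alpha_i=\ell_i-\ell_{i+1}$, for $i\in\ZZ/N$.

The affine Weyl group $W_a$ permutes the $\ell_i$. We write $\sigma_w$ for its elements in $F\rtimes W_a$, and $\sigma_i$ for the simple reflections. The translation by $\lambda\in\ZZ^N$ is $\tau^\lambda:\ell_i\mapsto\ell_i+\bar\lambda_i\hbar$. Let $H\subset F\rtimes W_a$ be generated by $S$ and the elements
\[
s_i=\frac{\hbar}{\alpha_i}+\sigma_i\,\frac{\alpha_i+\hbar}{\alpha_i}.
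\]
This is the trigonometric Cherednik algebra with both parameters equal to $\hbar$. It is presented by the Coxeter relations and $s_iu-\sigma_i(u)s_i=\hbar(u-\sigma_iu)/\alpha_i$. We have $H=\QQ[W_a]\otimes S$, where $\QQ[W_a]$ is spanned by the products $s_w$. For $I\subsetneq\ZZ/N$, let $W_I$ and $H_I$ be the parabolic subgroup and subalgebra.

Put $V=\prod(\ell_i-\ell_j)$ and $\Pi=V\prod(\ell_i-\ell_j+\hbar)$, with products over $1\le i<j\le N$. The symmetriser is
\begin{equation}\label{eq:sym}
\ee=\frac1{N!}\sum_{w\in W}s_w=\frac1{N!}\sum_{w\in W}\sigma_w\frac{\Pi}{V^2}.
\end{equation}

\subsection{Action on cycles}
Let $X$ be the space of points $x\in\Sigma$ together with chains $(E_i)_{i\in\ZZ}$ of Higgs bundles, where $E_0\in M$, each $E_{i-1}/E_i$ has length one, and $E_{i+N}=E_i(-x)$. Let $\hbar$ act as $c_1(K_\Sigma)$, and $\ell_i-\ell_j$ as $c_1(E_{i-1}/E_i)-c_1(E_{j-1}/E_j)$.

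Let $q_I:X\to X_I$ forget the $E_i$ with $i\in I$. Let $G_I$ be the product of the general linear groups of the remaining subquotients in a period, modulo scalars. The Higgs field defines a map $X_I\to[\mathfrak g_I/G_I\times\Gm]$, and $q_I$ is the pullback of the Grothendieck--Springer map $\tilde{\mathfrak g}_I\to\mathfrak g_I$. So the Gysin map $q_I^!$ is defined after any base change. Let $[X_I]$ be the class of the closure of the general locus. By Lemma \ref{lem:dim}, these classes pull back to one another.

Let $s_i$ act as $q_i^!q_{i*}-1$. Here $X$ lies in a $\mathbb P^1$-bundle over $X_i$ with tangent class $\alpha_i$, and is cut out by a section of a line bundle of class $\alpha_i+\hbar$. \emph{This is where we use that the Higgs field takes values in $K_\Sigma$.} For $i\in I$ the $s_i$ are convolutions with classes on the Steinberg variety of $G_I$. They therefore satisfy the relations of $H_I$, and we have $q_I^!q_{I*}=\sum_{w\in W_I}s_w$ and $q_{I*}q_I^!=|W_I|$ \cite{Lus1,CG}.

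Every defining relation of $H$ lies in some $H_I$. So $H$ acts on the Chow groups of any base change of $X\to B\times\Sigma$, and $\ee H\ee$ acts on those of $X_{\{1,\dots,N-1\}}=M\times\Sigma$.

Let $\omega$ be pullback along the shift $E_i\mapsto E_{i+1}$. It conjugates $H$ as the corresponding length zero element of $\ZZ^N\rtimes W$ does. By Lemma \ref{lem:dim}, $T_k=\binom Nk\ee\omega^k\ee$. By \eqref{eq:sym} this equals $V^{-1}e_k(\tau)V\ee$. Riemann--Roch gives $\omega(\theta)-\theta=\ell_1+\frac{N-1}{2N}\hbar$, which is also the increment of $\sum_{i=1}^N\ell_i^2/2\hbar$. Hence
\begin{equation}\label{eq:free}
r\in R\ \text{ acts as }\ V^{-1}r(\tau)V\ee,\qquad [-,\theta]\ \text{ acts as }\ \Big[-,\frac1{2\hbar}\sum\ell_i^2\Big].
\end{equation}

\subsection{Kernels}
Let $\cA=H^{\otimes3}$ and $\cA_I=H_I^{\otimes3}$, with tensor products over $\QQ[\hbar]$. Let $F\nu$ be a line on which the three copies of $F$ act equally, and let the diagonal $W_a$ fix $\nu$. Inducing to $W_a^3$ gives an $\cA$-module
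\[
\cK=\bigoplus_{w\in W_a^3/W_a}\sigma_wF\nu.
\]
Define $\cK_I\subset\cK$ in the same way from $W_I$. Put $\mu=\Pi^{-2}\nu$, and give it degree $0$. Then
\begin{equation}\label{eq:mu}
\sigma_i^{\otimes3}\mu=\Big(\frac{\alpha_i+\hbar}{\alpha_i-\hbar}\Big)^2\mu.
\end{equation}

A partition of the set $\ZZ/N$ determines a linear subspace of $\operatorname{Spec}S$, on which $\hbar=0$ and $\ell_i=\ell_j$ for $i,j$ in the same block. We call these subspaces \emph{flats}. Let $F^b$ be the ring of rational functions whose order of vanishing along every flat is nonnegative. It contains $\hbar/a$ for every root $a$, and $(a+\hbar)/a$ is a unit. So the \emph{bounded kernels} $\cK^b=\bigoplus\sigma_wF^b\mu$ form an $\cA$-submodule. Our model is
\[
U=(\cA\mu)[\hbar^{-1}]\cap\cK^b,\qquad U_I=(\cA_I\mu)[\hbar^{-1}]\cap\cK^b.
\]
These modules are graded in degrees $\ge0$. Let $U^\sing$ and $U_I^\sing$ consist of the elements of degree $0$ whose coefficients vanish at $\hbar=0$.

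Write $S=\QQ[\hbar,\alpha_i:i\in I]\otimes S_I^\perp$, where $S_I^\perp$ is generated by $N-1-|I|$ invariant linear forms. Denominators in $U_I$ are products of $\hbar$ and forms $a+n\hbar$, with $a$ a root of $W_I$. So it suffices to test boundedness along flats cut out by such roots. Hence $U_I=U_I^\ad\otimes S_I^\perp$, with $U_I^\ad$ torsion free over the first factor of $S$.

For a complex point $\psi$ of $\operatorname{Spec}S$, let $U_{I,\psi}$ be the base change of $U_I$ to the completion of $S_\CC$ along $W_I\psi$. Let $\mu_\psi$ be the component of $\mu$ at $\psi$.

\begin{nlemma}\label{lem:morita}
Let $I'\subset I$. Suppose that $a$ and $a\pm\hbar$ are nonzero at $\psi$ for all roots $a$ of $W_I$ which are not roots of $W_{I'}$. Then $\cA_I\otimes_{\cA_{I'}}U_{I',\psi}\to U_{I,\psi}$ is an isomorphism.
\end{nlemma}
\begin{proof}
The completion of $H_I$ is a matrix algebra over that of $H_{I'}$, with matrix units given by the $\sigma_u$ for $u$ minimal in $uW_{I'}$ \cite[\S8]{Lus2}. So induction is an equivalence. Its inverse takes the summand supported on $W_{I'}\psi$ in all three factors. This carries $\cK_I$ to $\cK_{I'}$ and respects boundedness. By \eqref{eq:mu}, each component of $\mu$ is a unit times $\sigma_u^{\otimes3}\mu_{\psi'}$ for some $\psi'\in W_{I'}\psi$. So it also carries $\cA_I\mu$ to $\cA_{I'}\mu$.
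\end{proof}

\subsection{From kernels to cycles}
Let $Z_I$ be the triple fibre product of $\tilde{\mathfrak g}_I$ over $\mathfrak g_I$, and let $\cY_I=\CH_*^{G_I\times\Gm}(Z_I)$. This is an $\cA_I$-module. For $I'\subset I$, smooth pullback followed by pushforward gives an $\cA_{I'}$-linear map $\cY_{I'}\to\cY_I$. We prove the following in Sections \ref{sec:steinberg} and \ref{sec:presentation}.

\begin{nprop}\label{prop:finite}
There are compatible $\cA_I$-linear maps $U_I\to\cY_I$ taking $\mu$ to the small diagonal. The image of $U_I^\sing$ is supported over the nonregular elements of $\mathfrak g_I$. The degree $0$ part of $U_I$ is $\QQ[W_I^3]\mu+U_I^\sing$.
\end{nprop}

\begin{nprop}\label{prop:pres}
The natural map $\operatorname{colim}_{I\subsetneq\ZZ/N}\cA\otimes_{\cA_I}U_I\to U$ is an isomorphism.
\end{nprop}

A class in $\cY_I$ may be pulled back to $X\times_{X_I}X\times_{X_I}X$, using $[X_I]$ and the smoothness of $[\mathfrak g_I/G_I\times\Gm]$. This is $\cA_I$-linear and compatible with changing $I$, since refined Gysin maps commute with each other and with pushforward. By the two propositions we get an $\cA$-linear map from $U$ to the Chow group of the triple product of $X$ over $B\times\Sigma$.

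Modifications at distinct points are independent. We can therefore make the same construction at $n$ points at once, using products of the $Z_I$. Applying $\frac1{N!}q_*^{\otimes3}$ at each point, where $q:X\to M\times\Sigma$, gives
\[
\rho:(\ee^{\otimes3}U)^{\otimes n}\to\CH_*(M^3_B\times\mathrm{Conf}_n\Sigma).
\]
This map has three properties.
\begin{enumerate}[(R1)]
\item It is linear over the copy of $(\ee H\ee)^{\otimes3}$ at each point.
\item We have $\rho(\,)=\mu_M$, and $\rho(\ee^{\otimes3}\mu,u_1,\dots,u_n)$ is the pullback of $\rho(u_1,\dots,u_n)$.
\item If $n>g$ and all $u_i$ lie in $U^\sing$, then $\rho(u_1,\dots,u_n)=0$.
\end{enumerate}
The first two hold by construction. For (R3), consider the degree $0$ part of $U$ modulo $\sum_I\QQ[W_a^3]U_I^\sing$. Since $s_i^{\otimes3}\mu-\mu\in U_{\{i\}}^\sing$, it is spanned by the $s_w\mu$ for $w\in W_a^3/W_a$. These are independent at $\hbar=0$, so $U^\sing=\sum_I\QQ[W_a^3]U_I^\sing$. The Higgs field can be nonregular on a subquotient at $x$ only if the spectral curve is singular over $x$, and a curve has at most $g$ singular points.

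\section{Proof of multiplicativity}\label{sec:mult}

\subsection{Proof of $[h,\Theta]=2\Theta$}
For an $R$-module $Q$, put $Q^\wedge=\widehat R\otimes_RQ$. We use the same notation for modules over $R^{\otimes3}$. This functor is exact and commutes with finite intersections. It does not change a module killed by a power of $\mathfrak m$, so $\rho$ extends to $(\ee^{\otimes3}U)^\wedge$.

By \eqref{eq:free}, the maps $r\mapsto[r,\theta]$ and $r\mapsto[[r,\theta],\theta]$ are differential operators $R\to\ee H\ee$. They therefore extend to $\widehat R$. By exactness we may compute with them in the Weyl algebra, in which $[\xi_i,\ell_j]=\hbar(\delta_{ij}-1/N)$. We find
\[
\sh=V^{-1}\Big(\sum\xi_i\ell_i-\frac{N-1}2\hbar\Big)V\ee,\qquad[\sh,\theta]=\sum\ell_i^2\,\ee.
\]
Since $\int\sum\ell_i^2=-2\theta$, we get $[h_0,\theta]=2\theta$. This proves the first claim of Proposition \ref{prop:mult}.

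\subsection{Local eigenvalues}
As $[[r,\theta],r']=-\hbar\langle r,r'\rangle$, the element $\sh$ acts naturally on $Q^\wedge$ for every $\ee H\ee$-module $Q$. Let superscripts indicate tensor factors, and put
\[
\sD=\sh^{(1)}+\sh^{(2)}+\sh^{(3)}+\frac{N^2-1}2\hbar.
\]

\begin{nlemma}\label{lem:eigen}
In $(\ee^{\otimes3}U)^\wedge$ there is a finite decomposition $\ee^{\otimes3}\mu=\sum_{j\ge0}\epsilon_j$ with $\sD\epsilon_j=j\hbar\epsilon_j$. For $j>0$ we have $\epsilon_j\in(\ee^{\otimes3}U^\sing)^\wedge$.
\end{nlemma}
\begin{proof}
Multiplication by $V^{\otimes3}$ identifies $\ee^{\otimes3}\cK^b$ with the part of $\cK'=\bigoplus\sigma_wF^bV^{-1}\nu$ which is alternating for the $\sigma_w$, $w\in W^3$. It turns $r$ into $r(\tau)$. By \eqref{eq:sym}, it takes $\ee^{\otimes3}\mu$ to $\mathrm{alt}(\Pi V^{-3}\nu)=\mathrm{alt}(V^{-1}\nu)$.

Let $O$ be the group algebra of the translations in $W_a$, and let $\widehat O=O^\wedge$ be the ring of power series in $\xi$. Letting $\widehat O$ act diagonally gives a map $\widehat O\otimes_OF\to\cK^\wedge$, $a\otimes u\mapsto au\nu$. It intertwines $\sD$ with
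\[
\sD_0=\sum\ell_i\xi_i+\tbinom N2\hbar.
\]

We first show that $\sD/\hbar$ preserves $\cK'^\wedge$. Its commutators with power series in the $\xi^{(a)}$ are again such series, and it commutes with $W^3$. So it is enough to show that $\sum\xi_i\otimes\ell_iu/\hbar$ lies in $\widehat O\otimes_OF^bV^{-1}$ when $u\in F^bV^{-1}$. By flatness we may test one flat at a time. Choose a basis of the span of $\ell_1,\dots,\ell_N$ which begins with a basis of the finite roots vanishing on the flat, and expand $\sum\xi_i\ell_i$ in it. For those roots $a$, the function $a/\hbar$ has order $0$. In each remaining term, the coefficient is a multiple of $\log\tau^\lambda$ with $\lambda$ tangent to the flat. This is divisible by $\tau^\lambda-1$, which raises the order along the flat.

It follows that $\sD/\hbar$ preserves the intersection $(\ee^{\otimes3}U)^\wedge$.

By partial fractions, $V^{-1}$ is a linear combination of functions $u=\prod\beta_k^{-n_k}$, where $\beta_1,\dots,\beta_{N-1}$ are independent roots of $W$, $n_k\ge0$ and $\sum n_k=\binom N2$. Write $\sum\ell_i\xi_i=\sum\beta_k\eta_k$. The operators $\beta_k\eta_k/\hbar$ commute. The function $\beta_k^{n_k}u$ is invariant under translations in the direction $\eta_k$, so it is killed by $\eta_k$. If $n_k=0$, this says $\eta_ku=0$. If $n_k>0$, it gives
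\[
\prod_{i=1}^{n_k}(\beta_k\eta_k+i\hbar)\,u=\eta_k^{n_k}\beta_k^{n_k}u=0,\qquad
\beta_k^{n_k-1}(\beta_k\eta_k+n_k\hbar)\,u=0.
\]
So $u$ is a sum of joint eigenvectors with integer eigenvalues $\ge-n_k$. Such an eigenvector is killed by a product of roots unless all its eigenvalues equal $-n_k$.

Thus $V^{-1}$ is a finite sum of eigenvectors of $\sD_0/\hbar$ with integer eigenvalues $j\ge0$. This gives the $\epsilon_j$, which have degree $0$. For $j>0$, the eigenvector is killed by a product of roots. Its reduction at $\hbar=0$ lies in $\widehat O\otimes_O\operatorname{Frac}(S/\hbar)=\operatorname{Frac}(S/\hbar)$, so the reduction is zero.
\end{proof}

\subsection{Global eigenvalues}
The next argument is patterned on the dilaton equation for $\psi$-classes. On $\Sigma^n$, let $K_i$ be the canonical class of the $i$-th factor, and put
\[
\Psi=\prod_{k=1}^n\Big(K_k+\sum_{l<k}\Delta_{lk}\Big)=\sum_{w\in S_n}\ \prod_{c\text{ cycle of }w}\Delta_cK_c.
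\]
Here $\Delta_c$ is the partial diagonal and $K_c$ is the canonical class at its point. Let $\Psi_i$ be the same sum with $K_c$ omitted for the cycle containing $i$. Equivalently, reorder the indices so that $i$ comes first, and omit the first factor. Then $K_i\Psi_i=\Psi$.

The class $\Psi_i$ restricts to zero on every diagonal. By symmetry it suffices to check this for $\Psi_1$ on $\Delta_{12}$ and $\Delta_{23}$. On the first, the factor $K_2+\Delta_{12}$ vanishes. On the second, the first two factors become $(K_2+\Delta_{12})\Delta_{12}=0$. So the product of $\Psi_i$ with a cycle depends only on the restriction of that cycle to $\mathrm{Conf}_n\Sigma$.

For positive integers $j_1,\dots,j_n$, choose an extension $\Xi$ of $\rho(\epsilon_{j_1},\dots,\epsilon_{j_n})$ to $M^3_B\times\Sigma^n$, and define
\[
\langle j_1,\dots,j_n\rangle=\int_{\Sigma^n}\Psi\cdot\Xi\in\CH_*(M^3_B).
\]
The empty bracket is $\mu_M$, and by (R3) the bracket vanishes for $n>g$. Put
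\[
\mathbf h=-\int\sD=h_0^{(1)}+h_0^{(2)}+h_0^{(3)}-(g-g_\Sigma).
\]

\begin{nlemma}\label{lem:ward}
We have $(\mathbf h-\sum_ij_i)\langle j_1,\dots,j_n\rangle=-\sum_{j>0}j\,\langle j,j_1,\dots,j_n\rangle$.
\end{nlemma}
\begin{proof}
Add a point $x_0$, and let $\Xi'$ be the result of applying $\sD$ at $x_0$ to the pullback of $\Xi$. By (R1) and (R2), over $\mathrm{Conf}_{n+1}\Sigma$ it equals $K_0\sum_jj\,\rho(\epsilon_j,\epsilon_{j_1},\dots,\epsilon_{j_n})$. Its restriction to $\Delta_{0i}$ is $\sD$ applied to $\Xi$ at $x_i$, which equals $j_iK_i\Xi$ over $\mathrm{Conf}_n\Sigma$.

Let $\Psi_0'$ be the class defined like $\Psi_i$, for the index $0$ on $\Sigma^{n+1}$. Sorting permutations by the image of $0$ gives
\[
\Psi_0'=\Psi+\sum_{i=1}^n\Delta_{0i}\Psi_i.
\]
Multiply by $\Xi'$ and integrate. The left side gives $\sum_jj\langle j,j_1,\dots,j_n\rangle$. The right side gives $(-\mathbf h+\sum_ij_i)\langle j_1,\dots,j_n\rangle$.
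\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mult}]
By Lemma \ref{lem:ward}, $\mathbf h$ acts triangularly on the span of the finitely many nonzero brackets, with eigenvalues $\ge0$. On the factor $\mot(J_\Sigma)$, the small diagonal has weight exactly $g_\Sigma$. So all weights of $\mu_M$ for $h^{(1)}+h^{(2)}+h^{(3)}$ are at least $g$. Since $h$ is antisymmetric, the component $L_i\otimes L_j\to L_k$ has weight $g+k-i-j$. It therefore vanishes for $k<i+j$.
\end{proof}

\section{Triple Steinberg varieties}\label{sec:steinberg}
Let $G$ be the adjoint group of $G_I$, let $\mathcal B$ be its flag variety, and let
\[
Z=\{(\mathfrak b_1,\mathfrak b_2,\mathfrak b_3,\gamma)\in\mathcal B^3\times\mathfrak g:\gamma\in\mathfrak b_1\cap\mathfrak b_2\cap\mathfrak b_3\}.
\]
Put $\cY=\CH_*^{G\times\Gm}(Z)$, so that $\cY_I=\cY\otimes S_I^\perp$. Grade it by codimension, with the small diagonal in degree $0$. Let $\Lambda$ be the equivariant Chow ring of a point, with augmentation ideal $\Lambda_+$.

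\begin{nlemma}\label{lem:hbar}
The class $\hbar$ is a nonzerodivisor on $\cY$. An element of $\cY/\hbar\cY=\CH_*^G(Z)$ of positive degree which is killed by a power of $\Lambda_+$ is zero.
\end{nlemma}
\begin{proof}
Let $Z'\subset T^*\mathcal B^3$ be the zero fibre of the moment map $z_1+z_2+z_3$, with $\Gm$ acting dually. Consider the hypersurface $\langle z_1+z_2+z_3,\gamma\rangle=1$ in $T^*\mathcal B^3\times\mathfrak g$. It is an affine bundle both over $(\mathcal B^3\times\mathfrak g)\setminus Z$ and over $T^*\mathcal B^3\setminus Z'$. So the equivariant motivic cohomology groups with supports in $Z$ and in $Z'$ agree. We may thus replace $Z$ by $Z'$, and degree $0$ then means half the dimension of $T^*\mathcal B^3$.

Take $G=\mathrm{PGL}_n$; for a product, use the product stratification. A point of $T^*\mathcal B^3$ is a vector space with three flags and endomorphisms $z_a$ which strictly lower them. Choose generic parabolic weights for the flags, and stratify by Harder--Narasimhan type. The strata are smooth, and the destabilising cocharacter has nonzero weights on their normal bundles. All Harder--Narasimhan factors are stable.

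Now impose $\sum z_a=0$. Extensions of the remaining factors by the first one are governed by a three-term complex of vector bundles. Its last cohomology is dual to the space of morphisms from the first factor to the rest, which is zero by slopes. So each stratum of $[Z'/G]$ is an iterated vector bundle stack over the stack of its stable factors. Its Chow group is a polynomial ring in variables $t$ over $\CH_*^{\Gm}(Q)$, where $Q$ is a product of smooth moduli spaces of stable objects. There is at least one variable unless the stratum is the stable one.

The Euler class of the normal bundle has a nonzero rational polynomial in $t$ as its leading term. It is thus a nonzerodivisor, and by the self-intersection formula the localisation sequences are short exact. All of this holds with or without $\Gm$.

The variety $Q$ is projective over an affine variety which $\Gm$ contracts to a point. The same argument, applied to its Bia{\l}ynicki-Birula strata, shows that $\CH_*^{\Gm}(Q)$ is free over $\QQ[\hbar]$. This proves the first claim.

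On an unstable stratum, $\mathrm{ch}_2(\mathfrak g)\in\Lambda_+$ is a nonzerodivisor, again by its leading term. So an element killed by a power of $\Lambda_+$ is determined by its restriction to the stable moduli space $Q$. The symplectic form on $Q$ has weight one. Hence the attracting set of a fixed component of dimension $c$ has codimension $\frac12\dim Q-c$, and $\CH^i(Q)=0$ for $i>\frac12\dim Q$. These are exactly the positive degrees.
\end{proof}

\begin{nlemma}\label{lem:tf}
The $\Lambda$-module $\cY$ is torsion free.
\end{nlemma}
\begin{proof}
By Lemma \ref{lem:hbar} we may invert $\hbar$. We may then replace $Z$ by its part over the nilpotent cone, since the complement is covered by finitely many open sets on which $\hbar=0$.

Stratify by nilpotent orbits. Let $T_e$ be a maximal torus of the stabiliser of a nilpotent $e$ in $G\times\Gm$. This stabiliser is connected, and the Springer fibre $\mathcal B_e$ has a $T_e$-stable affine paving. So the Chow group of each stratum equals its equivariant Borel--Moore homology, which is even. The localisation sequences are therefore short exact. Moreover, the Chow group of the stratum embeds in a free module over the Chow ring of $BT_e$. So the only possible associated primes are those of the subspaces $\operatorname{Lie}T_e$.

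For $e=0$ this prime is zero. In every case $T_e$ has distinct weights on a Jordan basis, so it fixes finitely many flags. Its fixed locus in $Z$ is then a disjoint union of linear spaces. By the localisation theorem \cite{EG}, the torus-equivariant Chow group of $Z$ is free at the prime of $\operatorname{Lie}T_e$. So no nonzero prime is associated.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
The three copies of $S$ act equally on the diagonal class. Its pushforward by $q_i$ in two factors lies in the image of $q_i^!$ in the third, so it is killed by $(1+s_i)\otimes(1+s_i)\otimes(1-s_i)$. We have
\[
1+s_i=(1+\sigma_i)\frac{\alpha_i+\hbar}{\alpha_i},\qquad1-s_i=\frac{\alpha_i-\hbar}{\alpha_i}(1-\sigma_i).
\]
Taking the component on which the three copies of $F$ agree, we see that \eqref{eq:mu} holds in the generic fibre of $\cY_I$. This gives a map from $\cK_I$ to that generic fibre. It is injective, because $\cK_I$ is a simple $(F\rtimes W_I)^{\otimes3}$-module. By Lemma \ref{lem:tf} we may regard $\cY_I$ and $U_I$ as submodules of the same space, compatibly with changing $I$.

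We show $U_I^\ad\subset\cY$ by induction on $I$. Let $u\in U_I^\ad$ be homogeneous. It lies in $\cY$ after inverting $\hbar$. By Lemma \ref{lem:morita} and induction, it also does so at every point with $\hbar=0$ other than the origin. Take $k\ge0$ minimal with $\hbar^ku\in\cY$. If $k>0$, the class of $\hbar^ku$ in $\cY/\hbar\cY$ is nonzero, has positive degree, and is killed by a power of $\Lambda_+$. This contradicts Lemma \ref{lem:hbar}.

Over the regular locus, $Z$ is finite over $\mathfrak g$, and its components are the classes $s_w\mu$ for $w\in W_I^3/W_I$. So a class of degree $0$ is a combination of these plus a class $u'$ supported over the nonregular locus. By the localisation theorem at the generic point of $\hbar=0$, the $s_w\mu$ form a basis of $\cY$ there, and $u'$ is divisible by $\hbar$ there. This proves the remaining claims.
\end{proof}

\section{A presentation of the module of kernels}\label{sec:presentation}
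We prove Proposition \ref{prop:pres} by a depth argument in the style of the Peskine--Szpiro acyclicity lemma. The colimit is $H_0$ of the complex
\[
\cC_k=\bigoplus_{|I|=N-1-k}\cA\otimes_{\cA_I}U_I,
\]
with the simplicial differential. We let $S$ act through the first factor of $\cA$.

\subsection{Localisation}
Fix a complex point $\chi$ of $\operatorname{Spec}S$, with complete local ring $\widehat S$. Let $\mathbb A$ be the real affine space $\hbar=-1$, cut into alcoves by the roots. Its base alcove is given by $\alpha_i>0$, and its faces of type $I$ are indexed by $W_a/W_I$.

Call a root $a$ \emph{integral} if $a(\chi)\in\ZZ\hbar(\chi)$. The integral roots form a product of affine root systems of type $A$. Its apartment $\mathbb A'$ is a quotient of $\mathbb A$, say of dimension $r$. Let $W_\chi$ be generated by the reflections in the roots vanishing at $\chi$. Let $\cD'\subset\mathbb A'$ be a closed fundamental chamber for $W_\chi$, with preimage $\cD\subset\mathbb A$.

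The module $\widehat S\otimes_SH$ is the direct sum of its parts supported on the cosets $W_\chi w$, where support refers to the basis $\sigma_w$. This follows by induction on length. If $w\alpha_i$ vanishes at $\chi$, right multiplication by $s_i$ preserves the coset. Otherwise $\alpha_i$ is invertible on that part, and the two terms of $s_i$ can be separated.

Consequently $\widehat S\otimes_S\cC$ is the chain complex of a cellular cosheaf $\cF$ on $\cD$. The value at the face $wW_I$ is a summand of the module induced from $U_{I,\psi}$, where $\psi=w^{-1}\chi$. By Lemma \ref{lem:morita}, $\cF$ is pulled back from $\cD'$. The fibres of $\cD\to\cD'$ are contractible, so local cohomology gives a spectral sequence
\begin{equation}\label{eq:ss}
H_k(\cD',H^i_\chi\cF)\Longrightarrow H^{i-k}_\chi(\cC).
\end{equation}

When $\hbar(\chi)=0$ we also need a grading. Grade the completion at each $\psi\in W_a\chi$ by the dilations centred at $\psi$. Give $\nu$ the degree $2\operatorname{ord}_\chi\Pi$, so that $\mu_\psi$ is a unit times an element of degree $0$. The completions of $H$ are generated by functions and by elements of degree $0$, namely $s_i$ where $\alpha_i$ vanishes and $\sigma_i$ elsewhere. So $\cF$ and its map to the completed kernels are graded. Bounded kernels have no components of negative degree.

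\begin{nlemma}\label{lem:depth}\leavevmode
\begin{enumerate}[(i)]
\item $H^i_\chi(\cC)=0$ for $i<N-r$.
\item If $\hbar(\chi)=0$, then $H^{N-r}_\chi(\cC)$ lies in degrees $\le r-N$.
\item If $\hbar(\chi)\ne0$ and $r>0$, then $H^{N-r}_\chi(\cC)=0$.
\end{enumerate}
\end{nlemma}
\begin{proof}
A $k$-cell of $\cD'$ lifts to a face with $|I|=r-k$, all of whose roots are integral. By the Bruhat order, $\cA\otimes_{\cA_I}U_I$ has an increasing filtration whose quotients are twists of $U_I=U_I^\ad\otimes S_I^\perp$. This module is finitely generated by Section \ref{sec:steinberg}, and has depth at least $N-|I|=N-r+k$. This gives (i).

For (ii), the relevant groups are
\[
H^{N-|I|}_\psi(U_I)=H^1_0(U_I^\ad)\otimes H_\psi^{N-1-|I|}(S_I^\perp).
\]
The first factor lies in negative degrees. Indeed, a homogeneous section of $U_I^\ad$ away from the origin is bounded along all flats but the origin, and is bounded there too if its degree is nonnegative. So the product lies in degrees $\le|I|-N\le r-N$.

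For (iii), note that $U_I^\ad$ is graded and torsion free. If $I\ne\emptyset$, it therefore has depth at least $2$ at closed points other than the origin. The only remaining term of \eqref{eq:ss} in degree $N-r$ is $H_r(\cD',H^N_\chi\cF)$, which vanishes by the next lemma.
\end{proof}

\subsection{Cycles of top dimension}

\begin{nlemma}
If $\hbar(\chi)\ne0$ and $r>0$, then $H_r(\cD',H^N_\chi\cF)=0$.
\end{nlemma}
\begin{proof}
A class is a finitely supported cycle. Its coefficient at an alcove $A$ of $\cD$, with point $\psi=w^{-1}\chi$, is an element
\[
c_A\in\cA\otimes_{S^{\otimes3}}H^N_\psi(S)=\CC[W_a]^{\otimes3}\otimes H^N_\psi(S).
\]
Let $\widehat S$ act on the last factor through $w$, and let $\mathfrak a_A$ be the annihilator of $c_A$. The cycle condition at a wall of $A$, with simple root $\alpha$ and reflections $s,\sigma$, has the following consequences.

(a) Suppose $\alpha\ne0,\hbar$ at $\psi$. Let $A'$ be the neighbouring alcove, and put $\phi=s-\hbar/\alpha$. By \eqref{eq:mu},
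\[
\phi^{\otimes3}\mu_\psi=\alpha^{-3}(\alpha-\hbar)(\alpha+\hbar)^2\mu_{\sigma\psi}.
\]
So multiplication by $\alpha^2-\hbar^2$ maps the module at the wall into the submodule generated by $\mu_\psi$. It follows that, up to a unit,
\[
(\alpha+\hbar)c_A=c_{A'}\phi^{\otimes3}.
\]

(b) Suppose that $\alpha=-\hbar$ at $\psi$ and that $c_{A'}=0$. By the same formula, the quotient of the module at the wall by that submodule is identified with $(1+s)^{\otimes3}\otimes\widehat S/(\alpha+\hbar)$. The element $c_A$ comes from the local cohomology of this quotient. So it is invariant under right multiplication by $s$ in each factor.

(c) Suppose $\alpha(\psi)=0$. Such a wall bounds only one alcove of $\cD$, and $\sigma=(s\alpha-\hbar)(\alpha+\hbar)^{-1}$ lies in the completed Hecke algebra. Consider the involution
\[
a\otimes u\mapsto a\sigma^{\otimes3}\otimes\Big(\frac{\alpha+\hbar}{\alpha-\hbar}\Big)^2\sigma(u).
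\]
By \eqref{eq:mu} and a comparison of ranks, the module at the wall is its invariant part. So $c_A$ is anti-invariant, and $\mathfrak a_A$ is stable under $\sigma$. On elements killed by $\alpha$, the involution is the identity, since each of the four occurrences of $\sigma$ contributes a sign. Hence if $u$ is invariant and $\alpha u\in\mathfrak a_A$, then $u\in\mathfrak a_A$. Thus $\mathfrak a_A$ is stable under the divided difference $(1-\sigma)/\alpha$.

On each factor of $\mathbb A'$, choose coordinates $v_1,\dots,v_n$, modulo a common shift, such that $\cD'$ is given by $v_1\ge\dots\ge v_n$ and the walls by $v_k-v_l\in\ZZ$. At a wall $v_k-v_l=m>0$, the alcove on the side of the origin has $\alpha=-m\hbar$ at $\psi$.

\emph{Step 1. The coefficient at the alcove $A_0$ of $\cD'$ touching the origin is zero.}
Follow a minimal gallery to $A_0$ from outside the support. It crosses each wall $v_k-v_l=1$ at most once. By (a), $\mathfrak a_{A_0}$ contains the product of the positive roots of $W_\chi$. By (c), it contains all iterated divided differences of this product, and hence it contains $1$.

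\emph{Step 2. A nonzero cycle has a coefficient of a special form.}
Among the vertices of the support, choose $p$ maximising the sum over the factors of $\max_kv_k-\frac1n\sum v_k$. Work around a face of $\cD$ of codimension $r$ over $p$, of type $I$.

In each factor, the alcoves of $\cD'$ at $p$ correspond to words $(p_{i_1},\dots,p_{i_n})$ rearranging the coordinates of $p$. The other vertices of the alcove are obtained by lowering the coordinates $i_1,i_2,\dots$ by one, in turn. The wall between consecutive letters $y,y'$ interchanges them, and has $\alpha=(y'-y)\hbar$ at $\psi$. Write $s_k$ for the reflection in the $k$-th of these walls.

We claim that every word in the support begins with $p_1,p_1-1,\dots,p_1-k+1$, for every $k$. For $k=1$ this follows from maximality, which also shows that the letter $p_1$ occurs only once. Assume the claim for $k$, and take a word in the support, with coefficient $c$ and letters $y,y'$ in positions $k,k+1$. If $k\ge2$, its neighbour across wall $k-1$ has coefficient zero. So $c$ is invariant under $s_{k-1}$ and is killed by $\alpha_{k-1}+\hbar$. If $y'\ne y$, the neighbour across wall $k$ also has coefficient zero. We exclude all cases but $y'=y-1$.
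\begin{itemize}
\item If $|y'-y|\ge2$, then $c=0$ by (a).
\item If $y'=y$, then $k\ge2$. The divided difference of $\alpha_{k-1}+\hbar$ is a nonzero constant, so $c=0$ by (c).
\item If $y'=y+1$, then $k\ge2$. Take a nonzero multiple $c'$ of $c$ killed by the maximal ideal. By (a), applied to the neighbour, $c'(1+s_k)^{\otimes3}=0$. But right multiplication by $1+s_k$ is injective on $\CC[W_a](1+s_{k-1})$, because no nonzero vector in a representation of $S_3$ is invariant under one simple reflection and anti-invariant under the other.
\end{itemize}
This proves the claim. We obtain an alcove $A$ with $c_A\ne0$ and $\alpha_i=-\hbar$ at $\psi$ for all $i\in I$. By (b), $c_A$ is right invariant under $W_I^3$.

\emph{Step 3. These two conclusions are incompatible.}
Apply (a) along a minimal gallery in $\cD$ from $A$ to an alcove over $A_0$. Let $\Phi\in\CC[W_a]$ be the product of the elements $\phi$, evaluated at the corresponding points. Let $c'$ be a nonzero multiple of $c_A$ killed by the maximal ideal. By Step 1, $c'\Phi^{\otimes3}=0$. By Step 2, $c'\in Q^{\otimes3}$, where
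\[
Q=\CC[W_a]\textstyle\sum_{w\in W_I}s_w\ \subset\ H\otimes_S\CC_\psi.
\]

This is the $H$-module induced from the character of $H_I$ with $s_i=1$ and $\alpha_i=\hbar$. Its weights, indexed by minimal coset representatives, are the points attached to the alcoves in the cone $v_k-v_{k+1}>1$. They are distinct. They are connected by invertible intertwiners $\phi$, since no wall $v_k-v_l\in\{0,\pm1\}$ meets this cone. Hence $Q$ is simple.

Right multiplication by $\Phi$ is $H$-linear. It is nonzero on $Q$, since the augmentation of $\Phi$ is a product of nonzero numbers $1-\hbar/\alpha$. So it is injective on $Q$, and $c'=0$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:pres}}
Let $\fp\subset S$ be a prime, and put $c=\dim S/\fp$. Choose a complex point $\chi$ whose kernel is $\fp$. The map $S_\fp\to\widehat S$ is flat, with regular closed fibre of dimension $c$. So $H^i_\fp(\cC_\fp)$ vanishes if and only if $H^{i+c}_\chi(\cC)$ does.

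If $\fp=0$, then $r=0$ and $\cF$ is constant. Its value at the base alcove embeds in the completed kernels. So generically $\cC$ is a resolution of a submodule of $\cK$.

If $\fp\ne0$, then $c\le\min(N-1,N-r)$, and $c\le N-1-r$ when $\hbar\in\fp$. Lemma \ref{lem:depth} (i) and (iii) then give $H^i_\fp(\cC_\fp)=0$ for $i\le0$. By the coniveau filtration, the homology of $\cC$ injects into its generic fibre. Thus $\cC$ is a resolution of a submodule $U'\subset U$, and $U'$ contains $\cA\mu$.

Suppose $U'\ne U$. Choose $u\in U$ whose class in $U/U'$ has prime annihilator $\fp$. Then $\hbar\in\fp$, and $u$ defines a nonzero class in $H^1_\fp(U'_\fp)$. So $H^{c+1}_\chi(\cC)\ne0$, which forces $c=N-1-r$. Hence $\fp$ is the ideal of a flat. Let $t_1,\dots,t_c$ be affine coordinates on this flat, centred at $\chi$. The fraction $u/t_1\cdots t_c$ defines a nonzero class in $H^{c+1}_\chi(U')$. As $u$ is bounded, the components of this class have degree at least $-c$. By Lemma \ref{lem:depth} (ii), they have degree at most $-c-1$. This contradiction proves the proposition. \qed

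\section{The Lefschetz filtration is opposite to the perverse filtration}\label{sec:opposite}
We prove Proposition \ref{prop:opp} in the category of mixed motives over the base. There Chow motives are the objects of weight $0$ \cite{Jin}. The functor $i^*$ preserves weights $\le0$, and $i^!$ preserves weights $\ge0$ \cite{Heb}. We also use that over a subfield of $\CC$, realisation is conservative on the thick subcategory generated by motives of abelian varieties and their Tate twists \cite{Wil}.

The statement is \'etale local on $B$. Deformations of a spectral curve as a cover of $\Sigma$ are local at the ramification points, where they are given by arbitrary deformations of a Weierstrass polynomial. So locally our family is pulled back from a family of covers, over a smooth connected base $B'$, which is versal for the singularities of every fibre. Its compactified Jacobian is smooth \cite{FGS}. Both $P_k$ and $L_{\le k}$ are defined over $B'$ and commute with the pullback, the latter by Lemma \ref{lem:dim}. We may therefore work over $B'$.

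Let $Q$ be the cone of $P_k\to L_{\le k}$. On the cohomology of a smooth Hitchin fibre, $(\Theta,h,f)$ is an $\mathfrak{sl}_2$-triple with $h$ preserving degrees, so $h$ acts on $H^i$ by $i-g$. The same then holds on all smooth fibres over $B'$. The decomposition theorem over $B'$ has full supports \cite{MY,MS}, so $Q$ has zero realisation.

Suppose $Q\ne0$, and let $i$ be the inclusion of a generic point $\eta$ of its support. After localising at $\eta$, the map $i^!Q\to i^*Q$ is an isomorphism. If the curve at $\eta$ is at worst nodal, its compactified Jacobian is geometrically stratified by semiabelian varieties. Then $i^*Q=0$ by conservativity.

Otherwise, versality implies that the codimension of $\eta$ exceeds the $\delta$-invariant of its curve \cite{DH}. The covectors on $B'$ whose pullback vanishes at some point of the fibre lie in a space of dimension $\delta$ \cite{FGS}. So there is a smooth hypersurface through $\eta$, with inclusion $j$, over which the compactified Jacobian is smooth. By purity, $j^!\mot(M)\to j^*\mot(M)$ is multiplication by the Chern class of the normal bundle, which is locally zero. Hence $i^!\to i^*$ vanishes on $\mot(M)$, and on its summands $P_k$ and $L_{\le k}$.

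Compare the triangles obtained by applying $i^!$ and $i^*$ to $P_k\to L_{\le k}\to Q$. The maps $i^!L_{\le k}\to i^!Q$ and $i^*Q\to i^*P_k[1]$ must vanish. So $i^*Q$ is a summand of $i^!P_k[1]$, which has weights $\ge1$, and also of $i^*L_{\le k}$, which has weights $\le0$. Again $i^*Q=0$. This contradicts the choice of $\eta$, and proves Proposition \ref{prop:opp}. \qed

\end{document}
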